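\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\usepackage[margin=1.0in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sh}{\mathsf{h}}

\title{Sharp quantitative marked length spectrum rigidity for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g_0$ be any smooth negatively curved metric on a closed surface, and let $g$ be a metric of pinched negative curvature whose marked length spectrum is within a factor $1\pm\eps$ of that of $g_0$. We construct a diffeomorphism between the two with biLipschitz constant $1+C(\eps\log(1/\eps))^{2/3}$, and we show that this rate is optimal, logarithm included. This improves a theorem of Butt, who obtained the rate $\eps^{1/8}$ for $g_0$ of constant curvature.
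\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed negatively curved manifold and let $\mathcal C$ be the set of nontrivial free homotopy classes of loops in $M$. Each $c\in\mathcal C$ contains exactly one closed geodesic, and its length $\cL_g(c)$ defines the \emph{marked length spectrum} of $g$. On surfaces, $\cL_g$ determines $g$ up to an isometry homotopic to the identity. This is a theorem of Otal \cite{Otal} and Croke \cite{Croke}, extended to Anosov metrics by Guillarmou--Lefeuvre--Paternain \cite{GLP}.

We are interested in the stability of this theorem. Suppose that
\begin{equation}\label{MLS}
1-\eps\le\frac{\cL_g(c)}{\cL_{g_0}(c)}\le1+\eps\qquad\text{for all }c\in\mathcal C.
\end{equation}
How far from isometric can $g$ and $g_0$ be?

Guillarmou--Lefeuvre \cite{GL} and Guillarmou--Knieper--Lefeuvre \cite{GKL} proved stability estimates in negative Sobolev norms when $g$ lies in a small $C^N$ neighborhood of $g_0$, for large $N$. Guedes Bonthonneau--Lefeuvre \cite{GBL} obtained an estimate in a negative H\"older--Zygmund norm for any real $N>3$. For surfaces on which only the curvature and injectivity radius are controlled, Butt \cite[Theorem A]{Butt1} showed by compactness that the biLipschitz distance tends to zero with $\eps$. She later obtained the rate $\eps^{1/8}$ when $g_0$ has constant curvature \cite[Theorem 1.1]{Butt2}. That proof relies on Katok's entropy inequality and on Fenchel--Nielsen coordinates, both of which are specific to constant curvature.

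In this paper we allow $g_0$ to have variable curvature, and we find the optimal rate.

\begin{thm}\label{main}
Let $M$ be a closed orientable surface of genus $G\ge2$. Let $g$ be a $C^2$ metric and $g_0$ a smooth metric on $M$, both with curvature in $[-b^2,-a^2]$, where $0<a\le b$. Suppose that $g_0$ has injectivity radius at least $i_0$ and that $|\nabla^kK_{g_0}|\le B_k$ for $k\ge1$. If \eqref{MLS} holds with $0<\eps\le1/2$, then there is a smooth diffeomorphism $F:(M,g)\to(M,g_0)$, homotopic to the identity, such that
\[
1-C\Big(\eps\log\frac1\eps\Big)^{2/3}\le\frac{\|DF(v)\|_{g_0}}{\|v\|_g}\le1+C\Big(\eps\log\frac1\eps\Big)^{2/3}
\]
for all nonzero $v\in TM$. The constant $C$ depends only on $G,i_0,a,b$ and $(B_k)$.
\end{thm}

In constant curvature we can take $B_k=0$, so that $C$ depends on the same data as in \cite{Butt2}. The rate cannot be improved at any $g_0$, whether or not its curvature is constant.

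\begin{thm}\label{sharp}
Let $g_0$ be as in Theorem \ref{main}, with $-b^2<K_{g_0}<-a^2$ at some point. There is $c>0$ with the following property. For every small $\eps>0$ there is a smooth metric $g$ with curvature in $[-b^2,-a^2]$ which satisfies \eqref{MLS}, and for which every homeomorphism $(M,g)\to(M,g_0)$ has biLipschitz constant at least $1+c(\eps\log(1/\eps))^{2/3}$.
\end{thm}

\begin{rem}\label{higher}
If $g$ is smooth and the first $k$ derivatives of $K_g$ are also bounded, our proof gives the rate $(\eps\log(1/\eps))^{(k+2)/(k+3)}$. In the other direction, we do not know whether the constant in Theorem \ref{main} can be made independent of $(B_k)$.
\end{rem}

\subsection*{Strategy of the proof}
As in \cite{Butt2}, we write $g=e^{2u}g_1$ and estimate the conformal factor; here $g_1$ belongs to a finite-dimensional family of smooth metrics near $g_0$. The curvature bounds control $\Delta u$, so the frequencies of $u$ above $\lambda$ contribute $O(\lambda^{-2})$. For the linearized problem, inverting the X-ray transform shows that the frequencies below $\lambda$ contribute $O(\lambda\eps\log(1/\eps))$. Balancing the two gives our rate.

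The difficulty is the nonlinear error, which is the square of the angle between corresponding geodesics of $g$ and $g_1$. In \cite{GL,GKL,GBL} the quadratic error is absorbed using closeness of the metrics in a strong norm. Under curvature bounds alone, it can be as large as the linear term. We control it by localizing to thin tubes the comparison of lengths and Liouville measures of Katok \cite{Katok} and Croke--Dairbekov \cite{CD}. This is done in Section \ref{sec:angle}, after the preparations of Section \ref{sec:setup} and the linear estimates of Section \ref{sec:linear}. We prove Theorem \ref{main} in Section \ref{sec:final} and Theorem \ref{sharp} in Section \ref{sec:sharp}.

\section{Setup and outline of the proof}\label{sec:setup}

By Cheeger--Gromov compactness, it suffices to prove Theorem \ref{main} uniformly for $g_0$ in a $C^\infty$-compact set of negatively curved metrics. The letters $C,c$ denote positive constants depending only on this set and on $a,b$. We enlarge $[a,b]$ so that the curvature bounds also hold for all nearby metrics. By approximation we may assume that $g$ is smooth.

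By the Schwarz lemma, $g$ is uniformly biLipschitz to the hyperbolic metric in its conformal class. By \eqref{MLS}, that metric stays in a compact part of Teichm\"uller space. This proves the theorem when $\eps$ is bounded below, so from now on $\eps$ is small.

\subsection{The conformal gauge}
We use \cite[Theorem A]{Butt1}, in the form recalled in \cite[Section 1]{Butt2}: given negative curvature pinching and bounds on the injectivity radii and diameters, \eqref{MLS} implies that $g$ and $g_0$ are $(1+o(1))$-biLipschitz equivalent as $\eps\to0$. The required bounds for $g$ follow from \eqref{MLS} and the Gauss--Bonnet formula.

\begin{lem}\label{gauge}
After pulling $g$ back by a diffeomorphism homotopic to the identity, we have
\[
g=e^{2u}g_1,\qquad g_1=g_0+\tau,
\]
where $\tau$ is trace-free and divergence-free for $g_0$. Moreover $|\Delta_{g_1}u|\le C$, and $|\tau|+\|u\|_{C^1}\to0$ uniformly as $\eps\to0$.
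\end{lem}

Here $|\tau|$ is the $C^0$ norm. It controls all $C^k$ norms of $\tau$ by ellipticity.

\begin{proof}
Consider a sequence of pairs with $\eps\to0$ and $g_0\to g_\infty$. The biLipschitz maps above change $\cL_{g_\infty}$ by factors tending to $1$. Only finitely many mapping classes change it by a factor at most $2$, so eventually these maps preserve $\cL_{g_\infty}$. By \cite{Otal,Croke} they are homotopic to isometries of $g_\infty$. Composing with the inverse isometries makes them homotopic to the identity.

Hence the Teichm\"uller distance from $[g]$ to $[g_0]$ tends to zero. Since $\tau\mapsto[g_0+\tau]$ is a local chart of Teichm\"uller space \cite{Tromba}, we get the stated form with $\tau\to0$. The maximum principle applied to
\begin{equation}\label{curv}
\Delta_{g_1}u=K_{g_1}-e^{2u}K_g
\end{equation}
bounds $u$, and therefore $\Delta_{g_1}u$.

We conclude as in \cite{Katok}. The average of $e^u$ on each closed $g_1$-geodesic is at least $1-o(1)$. Periodic measures are dense among invariant measures, so the same holds for its average on $M$. Comparing areas, the average of $e^{2u}$ is $1+o(1)$. Thus $e^u\to1$ in $L^2$, and the bound on $\Delta_{g_1}u$ gives $u\to0$ in $C^1$.
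\end{proof}

Until Section \ref{sec:sharp}, geometric objects refer to $g_1$ unless we say otherwise. Let $SM$ be the unit tangent bundle, $\varphi_t$ the geodesic flow, $X$ its generator, and $\pi_*$ integration over the fibers of $SM\to M$. Put $\hat\tau(v)=\frac12\tau(v,v)$ and let $\gamma_c$ be the closed geodesic in the class $c$. The Taylor expansion of the length \cite[Proposition 2.1]{GL} reads $\cL_{g_0}(c)=\int_{\gamma_c}(1-\hat\tau+O(|\tau|^2))$. Hence
\begin{equation}\label{standing}
\Big|\cL_g(c)-\int_{\gamma_c}(1-\hat\tau)\Big|\le\delta\,\cL_{g_1}(c)
\end{equation}
with $\delta=C(\eps+|\tau|^2)$. Until Section \ref{sec:final} we use only \eqref{standing} and Lemma \ref{gauge}, so $\delta$ may be replaced by any larger small number. We set $T=C_*\log(1/\delta)$, with $C_*$ so large that the terms $\delta^{-C}e^{-cT}$ arising below are at most $\delta$.

\subsection{The angle and the cohomological equation}
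Let $v\in S_x\tilde M$ have forward endpoint $\xi\in\partial\tilde M$. Let $\alpha(v)$ be the oriented angle from $v$ to the $g$-geodesic ray from $x$ to $\xi$. This defines a function on $SM$, and we put
\[
\rho=\|\alpha\|_\infty,\qquad\psi=e^u-1,\qquad q=e^u(1-\cos\alpha).
\]
If $\beta_\xi$ is a Busemann function of $g$, then
\begin{equation}\label{buse}
-d\beta_\xi(v)=e^u\cos\alpha=1+\psi-q.
\end{equation}
For a function $w$ on $M$, write $\partial_nw(v)=dw(v^\perp)$ and $\Lambda_tw=\int_0^t(\partial_nw)\circ\varphi_s\,ds$.

\begin{lem}\label{alpha}
The function $\alpha$ is uniformly H\"older continuous, and
\[
|\alpha|\le C\int_0^\infty e^{-ct}|\Lambda_tu|\,dt.
\]
In particular $\rho\to0$ as $\eps\to0$.
\end{lem}

\begin{proof}
Two vectors at small distance $r$ generate geodesics that stay at bounded distance for time $c\log(1/r)$. By the Morse lemma, so do the corresponding $g$-rays. Their initial directions therefore differ by $O(r^c)$.

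The formula for geodesic curvature under a conformal change gives
\[
X\alpha=\partial_nu+\kappa e^u\sin\alpha,
\]
where $\kappa\in[a,b]$ is the curvature of the $g$-horocycle centered at $\xi$. If $|\alpha|$ exceeded $C\|\nabla u\|_\infty$, then $\alpha$ would eventually be trapped near $\pi$ along the orbit. By \eqref{buse} this contradicts $\beta_\xi\to-\infty$. So $\alpha$ is small, and $X\alpha=\partial_nu+\tilde\kappa\alpha$ with $a/2\le\tilde\kappa\le2b$. Solving from $t=+\infty$ and integrating by parts gives the bound.
\end{proof}

The next lemma is an approximate Liv\v sic theorem; compare \cite{GoL}. It is the source of the logarithm in Theorem \ref{main}.

\begin{lem}\label{livsic}
There is a smooth function $U$ on $SM$ of mean zero, with $\|U\|_\infty\le C\log(1/\delta)$ and $\|U\|_{C^3}\le\delta^{-C}$, such that for all $t\ge0$
\begin{equation}\label{cohom}
XU=\psi+\hat\tau-q-h,\qquad\Big|\int_0^th\circ\varphi_s\,ds\Big|\le C\delta\Big(t+\log\frac1\delta\Big).
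\end{equation}
\end{lem}

\begin{proof}
The function $f=\psi+\hat\tau-q$ is uniformly H\"older. By \eqref{buse} and \eqref{standing}, its averages on closed orbits lie in $[-\delta,\delta]$. Let $r=\delta^C$ with $C$ large. By shadowing, the integral of $f$ is $O(\delta(1+t))$ on any closed pseudo-orbit of length $t$ with at most three jumps of size $2r$.

By the local product structure, any two vectors are joined, up to errors $r$ at the ends, by an orbit segment of length comparable to $\log(1/\delta)$. Fix $v_*\in SM$. Let $U_0(v)$ be the integral of $f$ over a measurably chosen such segment from $v_*$ to $v$. Suppose $v'$ is $r$-close to $v$ and $v''$ is $r$-close to $\varphi_tv$. We have two paths from $v_*$ to $v''$, one direct and one through $v$. Closing both with the same segment from $v''$ to $v_*$ gives
\[
\Big|U_0(v')+\int_0^tf(\varphi_sv)\,ds-U_0(v'')\Big|\le C\delta\Big(t+\log\frac1\delta\Big).
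\]
Now mollify $U_0$ at scale $r$ and subtract the mean.
\end{proof}

Let $\mu$ and $\bar\mu$ be the Liouville currents of $g_1$ and $g$, viewed as measures on pairs of points of $\partial\tilde M$. We normalize them to be $\cos\theta\,ds\,d\theta$ on a transversal curve, where $s$ is arclength and $\theta$ is the angle with the normal. As in \cite[Section 2]{Butt1}, we compare them on boxes.

\begin{lem}\label{box}
Let $Q=[\eta,\eta']\times[\xi,\xi']$ be a box whose $g_1$-geodesics all pass through a ball of small radius $r$ in $S\tilde M$. Then $|\bar\mu(Q)-\mu(Q)|\le C(\delta T+|\tau|r)$.
\end{lem}

\begin{proof}
Let $\langle\eta,\xi\rangle$ be the value of $\beta_\eta+\beta_\xi$ on the $g$-geodesic from $\eta$ to $\xi$. By Otal's cross-ratio formula \cite{Otal}, $\bar\mu(Q)$ is the alternating sum of these numbers over the corners of $Q$. Truncate the four corner $g_1$-geodesics at $g_1$-horocycles centered at the four ideal points. By the same formula for $g_1$, the alternating sum of their lengths is $\mu(Q)$.

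On the segment from $x_-$ to $x_+$ of the geodesic $(\eta,\xi)$, equation \eqref{buse} gives
\[
\int e^u\cos\alpha=\langle\eta,\xi\rangle-\beta_\eta(x_-)-\beta_\xi(x_+)+\big(\beta_\eta(x_-)+\beta_\xi(x_-)-\langle\eta,\xi\rangle\big).
\]
The last term is a continuous function on $SM$, evaluated at the initial vector. As the horocycles shrink, the ends of the segments approach each other in pairs, so all terms but the first cancel in the alternating sum. Thus $\bar\mu(Q)-\mu(Q)$ is the limit of the alternating sums of the integrals of
\[
e^u\cos\alpha-1=XU+h-\hat\tau .
\]
The left side is H\"older, so stopping at horocycles at distance $T$ costs $O(\delta)$. On what remains, $XU$ contributes $O(\delta)$ and $h$ contributes $O(\delta T)$. Pairing asymptotic geodesics shows that $\hat\tau$ contributes $O(|\tau|r)$.
\end{proof}

\subsection{Outline}
We first treat $q=O(\rho^2)$ as an error term in \eqref{cohom}. This bounds the integrals of $u$ over unit geodesic segments by $CT^4(\rho^2+\delta)$. We then show that $\rho^2\le\delta^{1-o(1)}$. Finally, we prove that $q$ is much smaller than $\delta$ on average over the geodesics through any ball of radius at least $\delta^{1/3}$. This gain makes the losses in the first two steps harmless.

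\section{Integrals of the conformal factor along geodesics}\label{sec:linear}

For a function $w$ on $M$ or $SM$, let
\[
\|w\|_X=\sup_{v\in SM,\ 0\le t\le1}\Big|\int_0^tw(\varphi_sv)\,ds\Big|.
\]
Let $\chi_0$ be an even smooth cutoff, equal to $1$ near $0$, with support small compared to the injectivity radius. For $\nu\ge2$, let $\Pi_\nu=\chi_0(-\Delta/\nu^2)$. For $w$ on $M$ we have
\begin{equation}\label{bern}
\|w\|_{H^{-1}}\le C\|w\|_X,\qquad\|\Pi_\nu w\|_\infty+\|\partial_n\Pi_\nu w\|_X\le C\nu\|w\|_X.
\end{equation}
Indeed, near a short geodesic segment take polar coordinates in which it is radial. Then $w=\partial_tm$ with $|m|\le C\|w\|_X$. The operators $\Pi_\nu\partial_t$, $\nabla\Pi_\nu$ and $[\nabla\Pi_\nu,\partial_t]$ have norm $O(\nu)$ on $L^\infty$, and \eqref{bern} follows.

Since $|\Delta\psi|\le C$, we also have $\|\psi-\Pi_\nu\psi\|_\infty\le C\nu^{-2}$ and $\|\nabla\psi\|_\infty\le C\|\psi\|_\infty^{1/2}$. Optimizing $\nu$ gives $\|\psi\|_\infty\le C\|\psi\|_X^{2/3}$. As $u=\psi+O(\psi^2)$, we obtain
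\begin{equation}\label{interp}
\|u\|_X\le C\|\psi\|_X,\qquad\|u\|_{C^1}\le C\|\psi\|_X^{1/3}.
\end{equation}

The operator $\mathsf Nw=\pi_*\int\chi_0(t)\,w\circ\varphi_t\,dt$ is an elliptic pseudodifferential operator of order $-1$ on $M$; see \cite{SU}. Let $\sQ$ be a parametrix. It has order $1$, so the kernel of $\Pi_\nu\sQ$ satisfies
\begin{equation}\label{kernel}
|(\Pi_\nu\sQ)(x,y)|\le C\min\big(\nu,d(x,y)^{-1}\big)^3.
\end{equation}
The same bound holds for the commutator of $\Pi_\nu\sQ$ with a smooth vector field.

\begin{lem}\label{loglip}
If $|W|,|XW|\le1$ on $SM$, then $\|\Pi_\nu\sQ\pi_*W\|_X\le C(\log\nu)^2$.
\end{lem}

\begin{proof}
Take Fermi coordinates $g_1=\Gamma^2dt^2+ds^2$ along a short geodesic segment, and let $\theta$ be the angle with $\partial_t$. Then $\Gamma_s=O(s)$ and
\[
X=\Gamma^{-1}\cos\theta\,(\partial_t+\Gamma_s\partial_\theta)+\sin\theta\,\partial_s.
\]
Let $\zeta(\theta)$ be a cutoff to $|\sin\theta|\ge r$, at scale $r$. In the sense of distributions,
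\[
\partial_s\int\zeta W\,d\theta=\int\frac{\zeta\,XW}{\sin\theta}\,d\theta-\frac1\Gamma\,\partial_t\int\zeta W\cot\theta\,d\theta+\frac{\Gamma_s}\Gamma\int W\,\partial_\theta(\zeta\cot\theta)\,d\theta.
\]
For $|s|\le r$, the integral of the right side over an interval of $t$ is $O(\log(1/r))$. The omitted angles have measure $O(r)$. Hence $m(t,s)=\int_0^t\pi_*W(t',s)\,dt'$ satisfies $|m(x')-m(x)|\le Cr\log(1/r)$ whenever $x$ lies on the axis and $d(x,x')\le r\le c$.

Cut off $m$ and $\partial_t$ away from the segment. Then $\pi_*W-\partial_tm$ is bounded and vanishes near the segment, so it contributes $O(1)$. Write
\[
\Pi_\nu\sQ\,\partial_tm=\partial_t\Pi_\nu\sQ m+[\Pi_\nu\sQ,\partial_t]m.
\]
Both $\Pi_\nu\sQ$ and the commutator satisfy \eqref{kernel} and send $1$ to a bounded function. Applied to $m$, they are therefore $O((\log\nu)^2)$ on the axis. Integrating in $t$ finishes the proof.
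\end{proof}

For $x,y\in\tilde M$, let $J(x,y)$ be the area density at $y$ in polar coordinates about $x$. Let $\mathbf v(x,y)\in S_y\tilde M$ be the final tangent vector of $[x,y]$. We recall a standard consequence of hyperbolicity.

\begin{lem}\label{dist}
On $\{d(x,y)\ge c\}$, all derivatives of positive order of $d$ and $\log J$ are bounded. Those which involve both $x$ and $y$ are $O(e^{-cd})$, and so are the $x$-derivatives of $\mathbf v$ of positive order.
\end{lem}

\begin{proof}
In Fermi coordinates along a segment of length $d$, nearby geodesics solve a boundary value problem with linearization $\ddot s=ks$, where $k\ge a^2$. By the maximum principle, its solution operator is bounded uniformly in $d$ for the sup norms with weights $1$, $e^{at/2}$ and $e^{a(d-t)/2}$. By induction on the order, a derivative of the geodesic with respect to its endpoints is $O(e^{-at/2})$ at time $t$ if it involves $x$. It is $O(e^{-a(d-t)/2})$ if it involves $y$. The same bounds follow for the Riccati solution $\dot J/J$ at times $t\ge c$, because the linearized Riccati equation contracts at rate at least $2a$. Now integrate along the geodesic.
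\end{proof}

Let $\chi_T$ be an even cutoff with bounded derivatives, equal to $1$ on $[-T,T]$ and supported in $[-T-1,T+1]$. Define
\begin{equation}\label{decomp}
W=\int\chi_T(t)\,(q+h)\circ\varphi_t\,dt,\qquad\psi_1=\sQ\pi_*W,\qquad\psi_2=\psi-\psi_1.
\end{equation}
This is a finite-time version of the inversion used in \cite{Gui,GL}.

\begin{prop}\label{linear}
If $\eps$ and $\delta$ are small, then $\|\psi\|_X+|\tau|+\|\psi_2\|_{C^1}\le CT^4(\rho^2+\delta)$.
\end{prop}

\begin{proof}
Put $\sm=\|U\|_\infty+|\tau|$ and $\sh=T(\rho^2+\delta)$. The integral of $q+h$ over any orbit segment of length at most $2T+2$ is $O(\sh)$. In particular $|W|+|XW|\le C\sh$, and $\|\psi\|_X\le C(\sm+\sh)$ by \eqref{cohom}.

\textbf{Step 1: $\|\psi_2\|_{C^1}\le C(\sm+\sh)$.}
Integrating \eqref{cohom} against $\chi_T$ gives
\[
\mathsf N\psi=\pi_*W-\pi_*\int\chi_0\,\hat\tau\circ\varphi_t\,dt-\mathcal R,
\]
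where the middle term is $O(|\tau|)$ in $C^3$, and
\[
\mathcal R(x)=\sum_\pm\int_{\tilde M}\frac{(\chi_T-\chi_0)(d)\,\big(\psi(y)+\hat\tau(\mathbf v)\big)\pm\chi_T'(d)\,U(\pm\mathbf v)}{J(x,y)}\,dy.
\]
Differentiate $\mathcal R$ at most three times in $x$, and return to polar coordinates. By Lemma \ref{dist}, the terms in which a derivative falls on $\mathbf v$ are $O(|\tau|+\delta^{-C}e^{-cT})$. The other terms containing $U$ are $O(\sm)$. In the remaining ones, $\psi+\hat\tau=XU+q+h$ is integrated along each ray against a weight with bounded supremum and total variation. Integration by parts bounds them by $C(\sm+\sh)$.

So $\|\mathcal R\|_{C^3}\le C(\sm+\sh)$. We apply $\sQ$ and bound the smoothing remainder using \eqref{bern}.

\textbf{Step 2: $\|\psi_1\|_X\le CT^2\sh$.}
Lemma \ref{loglip} gives this bound for $\Pi_{1/\delta}\psi_1$. Since $\sm+\sh\le CT$, Step 1 gives $\|\psi_1\|_{C^1}\le CT$. Hence $|\psi_1-\Pi_{1/\delta}\psi_1|\le C\delta T\le C\sh$.

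\textbf{Step 3: $\sm\le CT^3\sh$.}
This will complete the proof. Write
\[
XU=(\psi_2+\hat\tau)+(\psi_1-q-h).
\]
The first term has $C^1$ norm $O(\sm+\sh)$. The second has integral $O(T^3\sh)$ over orbit segments of length at most $T$. Compare two points of a local strong stable or unstable leaf by flowing for time $\pm T$. The local product structure then gives
\[
|U(v)-U(v')|\le C\sm\,d(v,v')+CT^3\sh.
\]
Suppose the claim fails along a sequence with $\eps\to0$ and $T^3\sh/\sm\to0$. Divide by $\sm$ and pass to a subsequence. We obtain a smooth negatively curved limit metric, Lipschitz functions $U_\infty$ and $\psi_\infty$, and a trace-free, divergence-free tensor $\tau_\infty$, with
\[
XU_\infty=\psi_\infty+\hat\tau_\infty,\qquad\int U_\infty=0,\qquad\|U_\infty\|_\infty+|\tau_\infty|=1.
\]

We now use the argument of Guillemin--Kazhdan \cite{GK}, which needs only $U_\infty\in H^1$. Write $X=\eta_++\eta_-$, where $\eta_\pm$ shifts the vertical Fourier degree by $\pm1$, and let $U_n$ be the Fourier modes of $U_\infty$. Negative curvature gives $\|\eta_+U_n\|^2\ge\|\eta_-U_n\|^2+cn\|U_n\|^2$ for $n\ge0$. For $n\ge2$ the equation gives $\eta_-U_{n+2}=-\eta_+U_n$. Since $\|\eta_+U_n\|\to0$, all modes with $|n|\ge2$ vanish.

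Thus $U_\infty$ is the sum of a function on $M$, which must be constant, and a $1$-form. The symmetrized derivative of this form is $\tau_\infty/2$ plus a pure trace tensor. Pairing with $\tau_\infty$ gives $\tau_\infty=0$. The form is then dual to a conformal Killing field, so it vanishes because $G\ge2$. Hence $U_\infty=0$, a contradiction.
\end{proof}

\section{Controlling the angle between geodesics}\label{sec:angle}

\begin{prop}\label{angle}
For every $\sigma>0$, we have $\rho^{2+\sigma}\le\delta$ once $\eps$ is small enough.
\end{prop}

Suppose not. Increasing $\delta$, we may assume that $\delta=\rho^{2+\sigma}$, where $\rho$ is arbitrarily small. Put $L=T^4$. Proposition \ref{linear} and \eqref{interp} give
\begin{equation}\label{small}
\|u\|_X+|\tau|\le CL\rho^2,\qquad\|u\|_{C^1}\le\rho^{1/2}.
\end{equation}
We will measure the total squared displacement between corresponding geodesics in tubes of radius $R\rho$. We show that it grows at least like a fixed positive power of $R$, and also that it is bounded by an arbitrarily small power of $1/\rho$.

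Let $S_*=\rho^{-\vartheta}$. We write $o_*$ for any quantity bounded by $C\rho^cS_*^C$, where $c,C$ may depend on $\sigma$ but not on $\vartheta$. We take $\vartheta>0$ so small that each of the finitely many such terms below is bounded by a positive power of $\rho$. We work in a time window $|t|\le t_0+1$, where the constant $t_0$ is fixed in Lemma \ref{convex}. Constants may depend on $t_0$, except for those denoted $C_0$.

\subsection{Rescaling a tube}
Fix a unit-speed geodesic in $\tilde M$, which we call the axis. Take Fermi coordinates $(t,s,\theta)$ along it, and let $-k(t)$ be the curvature on the axis. Set
\[
s=\rho y,\qquad\theta=\rho p,\qquad\Phi(t,y)=\rho^{-2}u(t,\rho y),\qquad f=\partial_y\Phi.
\]
For $z\in\R^2$ with $|z|\le S_*^2$, let $(y,p)(t,z)$ describe the $g_1$-geodesic with $(y,p)(0,z)=z$. Let $(\bar y,\bar p)(t,z)$ describe the $g$-geodesic with the same endpoints at infinity. We call $z$ the label of both geodesics, and we put
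\[
Z=(Y,P)=(\bar y-y,\ \bar p-p).
\]
Let $\ell_z$ solve $\ddot\ell=k\ell$ with $(\ell,\dot\ell)(0)=z$.

The size of $Z$ has an intrinsic meaning. Let $\mathsf d(v)$ be the distance in $S\tilde M$ from $v$ to the set of tangent directions of the $g$-geodesic with the same endpoints. Then $\rho|Z|$ is comparable to $\mathsf d$. The $g$-rays from the footpoint of $v$ to these endpoints make an angle of at least $\pi-2\rho$. Since $K_g\le-a^2$, the footpoint is within $C\rho$ of the $g$-geodesic. As $\nabla\beta_\xi$ is uniformly Lipschitz, we get $|\alpha|\le C\mathsf d\le C\rho$. In particular $|Z|\le C$.

Define
\[
\cE(R)=\sup_{\text{axes}}\int_{|z|\le R}\int_{-1}^1|Z|^2\,dt\,dz .
\]
Let $j$ be the continuous function with $j(0)=1$ which solves $\ddot j=kj$ for $t\ne0$ and decays at $\pm\infty$. Then $a\le|\dot j/j|\le b$, and the linear flow up to time $t$ has norm at most $C_0/j(t)$. If $I$ is a unit interval in the time window, $t_1\in I$, and $1\le R\le S\le S_*^2$, then
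\begin{equation}\label{cover}
\int_{|z|\le S}\int_I|Z|^2\,dt\,dz\le C_0\,j(t_1)^{-1}(S/R)^2\,\cE(R).
\end{equation}
Indeed, at time $t_1$ these geodesics fill, up to $o_*$, an ellipse with semiaxes at most $S$ and $C_0S/j(t_1)$. Cover it by $C_0j(t_1)^{-1}(S/R)^2$ discs of radius $R/2$, and use the central geodesic of each disc as a new axis. Neither $\mathsf d$ nor the Liouville measure depends on the axis, so \eqref{cover} follows.

\begin{lem}\label{model}
In the rescaled tube the following hold.
\begin{enumerate}
\item $\dot y=p+o_*$, $\ \dot p=ky+o_*$, $\ \dot{\bar y}=\bar p+o_*$, $\ \dot{\bar p}=k\bar y+f(t,\bar y)+o_*$.
\item $\partial_yf=\bar k-k+\partial_t(o_*)+o_*$, where $a^2/2\le\bar k(t,y)\le2b^2$.
\item $|f(t,y)-f(t,y')|\le CT|y-y'|+o_*$.
\item The integrals of $\Phi(t,y(t,z))$ and $\Phi(t,\ell_z(t))$ over subintervals of the window are $O(L)$.
\item $|Z(t,z)-Z(t,z')|\le C|z-z'|^c$.
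\end{enumerate}
\end{lem}

\begin{proof}
A $g$-geodesic satisfies $\dot s=\Gamma\tan\theta$ and $\dot\theta=\Gamma_s+\Gamma u_s-u_t\tan\theta$. A $g_1$-geodesic satisfies the same equations with $u=0$. Together with \eqref{small}, this gives (1), and also $y-\ell_z=O(\rho S_*^C)$. Since $|f|\le\rho^{-1/2}$, item (4) follows from \eqref{small}.

Item (2) is \eqref{curv} with $\bar k=-e^{2u}K_g$, because $\partial_yf=u_{ss}$ and
\[
\Delta u=u_{ss}+\partial_t(u_t/\Gamma^2)+O(|\nabla u|).
\]
Item (3) holds because $\nabla u$ is log-Lipschitz when $\Delta u$ is bounded.

For (5), let $r=|z-z'|\le1$. The two $g_1$-geodesics are $C\rho$-close for $|t|\le c\log(1/r)$. So are the two $g$-geodesics, since $\mathsf d\le C\rho$. The curvature bounds on $g$ then make them $C\rho r^c$-close, in position and direction, for bounded $t$.
\end{proof}

\begin{lem}\label{seed}
We have $\cE(1)\ge cL^{-4}$.
\end{lem}

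\begin{proof}
Choose the axis so that $|\alpha|=\rho$ at its initial vector. Then $|Z(0,0)|\ge c$. With $\ell=\ell_{(L^2,0)}$, item (3) gives
\[
f(t,0)=\frac{\Phi(t,\ell(t))-\Phi(t,0)}{\ell(t)}+O(TL^2).
\]
By (4), we get $\int_0^tf(t',0)\,dt'=O(1/L)$ for $|t|\le L^{-4}$. For $z=0$ we have $\dot Y=O(1)$ and $\dot P=f(t,0)+O(T)$. Hence $|Z(t,0)|\ge c/2$ for $|t|\le L^{-4}$, and (5) concludes the proof.
\end{proof}

In particular, terms $o_*$ are negligible compared with $\cE(R)$ for $R\ge1$.

\subsection{A localized comparison of lengths}
From now on $R_0\le R\le S_*^{1/3}$, with $R_0$ a large constant. Let $w(z)\in[0,1]$ be a smooth cutoff, equal to $1$ for $|z|\le R$ and supported in $|z|\le2R$, with $|\nabla w|\le C/R$.

\begin{lem}\label{convex}
If $t_0$ is large enough, there is a uniformly Lipschitz function $\chi\ge0$, supported in $[-t_0,t_0]$, such that
\[
\int_{|z|\le R}\int_{-1}^1|Z|^2\,dt\,dz\le\tfrac18\cE(R)+C|\cI|+o_*,
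\]
where $\cI=\iint\chi(t)w(z)\big(\Phi(t,\bar y)-\Phi(t,y)\big)\,dt\,dz$.
\end{lem}

\begin{proof}
By Lemma \ref{model}(2) and the Leibniz rule, for each fixed $z$ we have
\begin{align*}
Yf(t,\bar y)-\Phi(t,\bar y)+\Phi(t,y)&=\int_y^{\bar y}(y'-y)\,\partial_yf(t,y')\,dy'\\
&\ge\Big(\frac{a^2}4-\frac k2\Big)Y^2+\frac d{dt}(o_*)+o_*.
\end{align*}
Also $\dot Y=P+o_*$ and $\dot P=kY+f(t,\bar y)+o_*$. Therefore
\begin{equation}\label{virial}
\frac d{dt}(YP+o_*)\ge P^2+\Big(\frac k2+\frac{a^2}4\Big)Y^2+\Phi(t,\bar y)-\Phi(t,y)+o_*.
\end{equation}
Choose $\kappa>0$ with $2b\kappa+\kappa^2=a^2/4$. Let $\chi$ be $j(t)e^{-\kappa|t|}$, smoothly cut off on $t_0-1\le|t|\le t_0$. Its corner at $0$ is concave, so as measures
\[
\ddot\chi\le\Big(k+\frac{a^2}4\Big)\chi+C_0e^{-\kappa t_0}j\,\mathbf 1_{\{t_0-1\le|t|\le t_0\}}.
\]
Integrate \eqref{virial} against $\chi$. The left side becomes $\frac12\int Y^2\ddot\chi+o_*$. Integrating also against $w$ and using \eqref{cover}, we get
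\[
\iint\chi w\Big(P^2+\frac{a^2}8Y^2\Big)\,dt\,dz\le C_0e^{-\kappa t_0}\cE(R)-\cI+o_*.
\]
On $[-1,1]$ the function $\chi$ is bounded below independently of $t_0$. It remains to take $t_0$ large.
\end{proof}

The two families of geodesics carry almost the same Liouville measure. As a result, the two terms of $\cI$ cancel except near the edge of the tube. To make this precise, set
\[
\cA(R)=\int_{R/2\le|z|\le4R}\int_{-t_0}^{t_0}|Z|^2\,dt\,dz,\qquad
\|N\|_R^2=R^{-1}\|\partial_tN\|_{L^2}^2+R\|\partial_yN\|_{L^2}^2.
\]

\begin{lem}\label{flux}
There is $N\in H^1(\R^2)$, supported in $[-t_0,t_0]\times[-CR,CR]$, with
\[
\cI=\iint fN\,dt\,dy+o_*,\qquad\|N\|_R^2\le C\cA(R)+o_*.
\]
\end{lem}

\begin{proof}
Divide $\mu$ and $\bar\mu$ by $\rho^2$ and view them as measures in $z$, so that $d\mu=(1+o_*)\,dz$. Suppose $\Theta$ is supported in $|z|\le4R$ and satisfies $|\Theta(z)-\Theta(z')|\le S_*^C|z-z'|^c+o_*$. We claim that
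\begin{equation}\label{transfer}
\int\Theta\,d\bar\mu=\int\Theta\,d\mu+o_*.
\end{equation}
The weak stable and unstable foliations of $g_1$ are $C^1$ \cite{HP} and uniformly transverse. Hence the support of $\Theta$ can be tiled by $O(R^2r^{-2})$ boxes of diameter at most $r\le1$ in the variable $z$. By Lemma \ref{box}, the two measures of each box differ by $O(\rho^\sigma T+L\rho)$. Replace $\Theta$ by a constant on each box and take $r$ to be a small power of $\rho$. This proves \eqref{transfer}.

The function $\Theta=w\int\chi\,\Phi(t,\bar y)\,dt$ satisfies these hypotheses. To see this, let $y'(t)$ be either $y(t,z)$ or $\bar y(t,z')$, where $|z-z'|\le1$. By Lemma \ref{model}(1) and (3),
\[
\Phi(t,y')-\Phi(t,\bar y)=(y'-\bar y)(\dot{\bar p}-k\bar y)+O(T|y'-\bar y|)+o_*.
\]
Integrate against $\chi$, and move the derivative off $\bar p$. The first choice of $y'$ bounds $\Theta$, by (4). The second gives its modulus of continuity, by (5). Consequently
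\[
\cI=\iint\chi w\,\Phi(t,\bar y)\,dt\,d\bar\mu-\iint\chi w\,\Phi(t,y)\,dt\,d\mu+o_*.
\]
By \eqref{transfer}, we may multiply $\bar\mu$ by a constant $1+o_*$ so that $\int w\,d\bar\mu=\int w\,d\mu$.

Let $m(t,\cdot)$ be the density of the image of $w\mu$ under $z\mapsto y(t,z)$. Let $\bar m(t,\cdot)$ be the density of the image of $w\bar\mu$ under $z\mapsto\bar y(t,z)$. Their masses agree, so
\[
n(t,y)=\int_y^\infty(\bar m-m)(t,y')\,dy'
\]
is supported in $|y|\le CR$. Moreover $\cI=\iint\chi fn+o_*$, and we take $N=\chi n$.

Given a state $(y,p)$ at time $t$, let $z$ and $z'$ be the labels of the $g$-geodesic and the $g_1$-geodesic with that state. Put $\Omega(t,y,p)=w(z)-w(z')$. In the variables $(y,p)$, the two Liouville measures are $(1+o_*)\,dy\,dp$ and the two velocities are $p+o_*$. The continuity equation therefore gives
\[
\partial_yn=-\int\Omega\,dp+o_*,\qquad\partial_tn=\int p\,\Omega\,dp+o_*.
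\]
Now $|z-z'|\le C|Z(t,z)|\le C$. So $|\Omega|\le C|Z(t,z)|/R$, and $\Omega$ vanishes unless $R-C\le|z|\le2R+C$. Applying \eqref{transfer} to $\int|Z|^2dt$ times a cutoff, we get
\[
\iiint\Omega^2\,dy\,dp\,dt\le CR^{-2}\cA(R)+o_*,
\]
where $t$ ranges over $[-t_0,t_0]$. Since $|p|\le CR$ on the support of $\Omega$, Cauchy--Schwarz gives $\|n\|_R^2\le C\cA(R)+o_*$ on this range. Finally, $\|n\|_{L^2}\le CR\|\partial_yn\|_{L^2}$ controls the term $\dot\chi n$.
\end{proof}

\subsection{Two estimates for the error}

\begin{lem}\label{fourier}
Let $N$ be as above, and let $A$ be any fixed positive power of $1/\rho$. For small $\rho$,
\begin{align}
\Big|\iint fN\Big|&\le C\,\cE(R)^{1/2}\,\|N\|_R,\label{crude}\\
\Big|\iint fN\Big|&\le C\big(TA^{-1/2}\cE(R)^{1/2}+AL\big)\|N\|_R.\label{fine}
\end{align}
\end{lem}

\begin{proof}
By Lemma \ref{model}(1)--(3), $f(t,\ell_z(t))=\frac d{dt}(P+o_*)+O(|Y|)+o_*$. Put $f^*(z)=C\|Z(\cdot,z)\|_{L^2}+o_*$, with the norm taken over the time window. For $\zeta$ supported in the window and $R\le S\le S_*$, we obtain with \eqref{cover}
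\begin{equation}\label{lines}
\Big|\int\zeta(t)f(t,\ell_z(t))\,dt\Big|\le\|\dot\zeta\|_{L^2}f^*(z),\qquad\int_{|z|\le CS}(f^*)^2\,dz\le C\Big(\frac SR\Big)^2\cE(R).
\end{equation}

We straighten the curves $\ell_z$. With $\ell=\ell_{(1,0)}\ge1$, take $\int_0^t\ell^{-2}$ and $y/\ell(t)$ as new variables $t$ and $y$. Replace $f$ by $\ell f$ and $N$ by $\ell^2N$. This preserves $\iint fN$ and the relation $f=\partial_y\Phi$. Up to constants it also preserves $\|N\|_R$, \eqref{lines}, and Lemma \ref{model}(3),(4). So we may assume that $\ell_z(t)=z_1+z_2t$.

For \eqref{crude}, write
\[
\iint fN=\frac1{2R}\int_{|z_2|\le R}\int(fN)(t,z_1+z_2t)\,dt\,dz.
\]
Apply \eqref{lines} with $\zeta(t)=N(t,z_1+z_2t)$. We have $\int_{|z_2|\le R}\|\dot\zeta\|_{L^2}^2dz\le CR^2\|N\|_R^2$, so Cauchy--Schwarz gives \eqref{crude}.

For \eqref{fine}, let $\zeta_0(t)$ be a cutoff in the window, equal to $1$ on the support of $N$. Let $\zeta_1$ be a cutoff equal to $1$ on $[-C,C]$ and supported in $[-2C,2C]$. Put $f_S=\zeta_0(t)\zeta_1(y/S)f$, so that $\iint fN=\iint f_RN$. Let $(\omega,\xi)$ be the Fourier variables dual to $(t,y)$.

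\textbf{Step 1: low frequencies.}
Define $N'$ by $\widehat{N'}=\zeta_1(R\xi/A)\widehat N$. By Lemma \ref{model}(4), $f$ is the derivative $\partial_t\partial_y$ of a function bounded by $CL$. Hence
\[
\Big|\iint f_RN'\Big|\le CL\big\|\partial_t\partial_y\big(\zeta_1(y/R)N'\big)\big\|_{L^1}\le CLAR^{-1/2}\|\partial_tN\|_{L^2}\le CAL\|N\|_R.
\]
It remains to bound the integral of $|\widehat{f_R}||\widehat N|$ over $|\xi|\ge A/R$.

\textbf{Step 2: slopes up to $S_*$.}
The Fourier transform of $\int f_S(t,z_1+z_2t)\,dt$ in $z_1$ is $\widehat{f_S}(-z_2\xi,\xi)$. When $|z_2|\le2S$, the cutoff defining $f_S$ has bounded derivative along the line. Plancherel's theorem and \eqref{lines} therefore give
\[
\iint_{|\omega|\le2S|\xi|}|\widehat{f_S}|^2\,\frac{d\omega\,d\xi}{|\xi|}\le C\Big(\frac SR\Big)^2\cE(R).
\]
For $S=2^iR\le S_*$, let $\Sigma_S$ be the set where $|\xi|\ge A/R$ and $S|\xi|/2<|\omega|\le S|\xi|$. When $S=R$ we omit the lower bound on $|\omega|$.

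If $S\ge2R$, then $f_R=\zeta_1(y/R)f_S$. So $\widehat{f_R}$ is the convolution of $\widehat{f_S}$ in $\xi$ with a Schwartz kernel of width $1/R$. Shifts of size at most $A/(2R)$ keep $\Sigma_S$ inside $\{|\omega|\le2S|\xi|\}$ and change $|\xi|$ by a bounded factor. The larger shifts have total weight $O(A^{-n})$ for every $n$. They are negligible because $|f|\le C\rho^{-1/2}$. Thus
\[
\iint_{\Sigma_S}|\xi|^{-1}|\widehat{f_R}|^2\le C(S/R)^2\cE(R).
\]
On $\Sigma_S$ we have $|\xi|\le CRA^{-1}S^{-2}(\omega^2+R^2\xi^2)$, so
\[
\iint_{\Sigma_S}|\xi|\,|\widehat N|^2\le CA^{-1}(R/S)^2\|N\|_R^2.
\]
Each of the $O(T)$ sets $\Sigma_S$ therefore contributes at most $CA^{-1/2}\cE(R)^{1/2}\|N\|_R$.

\textbf{Step 3: the remaining slopes.}
Here $|\omega|\ge S_*/(2R)$, so the $L^2$ norm of $\widehat N$ on this region is at most $CR^{3/2}S_*^{-1}\|N\|_R$. By Lemma \ref{model}(3), $f_R$ differs from $\zeta_0(t)\zeta_1(y/R)f(t,0)$ by $O(TR^{3/2})$ in $L^2$. The Fourier transform of the latter function is negligible on $|\xi|\ge A/R$, as in Step 2. Since $R^3\le S_*$, this region contributes at most $CT\|N\|_R$.
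\end{proof}

\begin{proof}[Proof of Proposition \ref{angle}]
We obtain a lower bound by the hole-filling argument of Widman \cite{Widman}. Fix an axis and an integer $n$, and suppose $8^nR\le S_*^{1/3}$. The annuli defining $\cA(8^iR)$ for $0\le i<n$ have disjoint interiors. By \eqref{cover}, one of them satisfies $\cA(8^iR)\le C\cE(8^nR)/n$. Apply Lemmas \ref{convex} and \ref{flux} and \eqref{crude} at the radius $8^iR$. Taking the supremum over axes gives
\[
\cE(R)\le\big(\tfrac18+Cn^{-1/2}\big)\cE(8^nR)+o_*.
\]
For a large constant $n$, it follows that $\cE(8^nR)\ge2\cE(R)$. Iterating from $R_0$ and using Lemma \ref{seed}, we find a constant $c_1>0$ such that
\[
\cE(S_*^{1/3})\ge cL^{-4}S_*^{c_1}.
\]

Now use \eqref{fine} instead, together with $\cA(R)\le C\cE(R)$. We get
\[
\cE(R)\le\big(\tfrac18+CTA^{-1/2}\big)\cE(R)+CAL\,\cE(R)^{1/2}+o_*,
\]
so $\cE(R)\le CA^2L^2$. Take $R=S_*^{1/3}$ and $A=S_*^{c_1/4}$. The two bounds give $S_*^{c_1/2}\le CL^6$, which is false for small $\rho$.
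\end{proof}

\section{Controlling the conformal factor}\label{sec:final}

We return to $\delta=C(\eps+|\tau|^2)$. Fix $0<\sigma\le1/40$. By Propositions \ref{linear} and \ref{angle} and \eqref{interp}, for small $\eps$ we have
\begin{equation}\label{almost}
\|u\|_X+|\tau|+\|\psi_2\|_{C^1}\le\delta^{1-\sigma}.
\end{equation}
In particular $|\tau|^2=o(\delta)$, so $\delta$ is comparable to $\eps$.

\begin{lem}\label{split}
We have $0\le q\le C\delta^{61/60}+q'$, where $q'\ge0$ and $\|q'\|_{L^1(SM)}\le C\delta^{7/5}$.
\end{lem}

\begin{proof}
We use the familiar gain of half a derivative for the X-ray transform:
\begin{equation}\label{half}
\|\Lambda_tw\|_{L^2(SM)}\le C(1+t)\|w\|_{H^{1/2}}.
\end{equation}
It suffices to check this for small $t$. Then $\|\Lambda_tw\|^2$ is a quadratic form in $\nabla w$ with kernel $2(t-d)_+J^{-1}\,n_x\otimes n_y$, where $n$ is the unit normal along $[x,y]$. Write $(t-d)_+=t\chi_0(d)-\min(t,d)\chi_0(d)$. The first term gives a pseudodifferential operator of order $-1$. The second gives a bounded symmetric kernel with gradient $O(1/d)$, so by Schur's test it maps $L^2$ to $H^1$ and $H^{-1}$ to $L^2$. Both therefore map $H^{-1/2}$ to $H^{1/2}$, which proves \eqref{half}.

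Let $\nu=\delta^{-7/15}$ and $u'=u-\Pi_\nu u$. Lemma \ref{alpha} and \eqref{bern} give
\[
q\le C\alpha^2\le C\nu^2\|u\|_X^2+q',\qquad q'=C\int_0^\infty e^{-ct}|\Lambda_tu'|^2\,dt.
\]
By \eqref{almost}, $\nu^2\|u\|_X^2\le\delta^{16/15-2\sigma}\le\delta^{61/60}$. Since $u$ is bounded in $H^2$, \eqref{half} gives $\|q'\|_{L^1}\le C\nu^{-3}=C\delta^{7/5}$.
\end{proof}

\begin{prop}\label{low}
For $2\le\lambda\le\delta^{-1/3}$, we have $\|\Pi_\lambda\psi\|_\infty\le C\lambda\delta T+C\delta^{1-\sigma}$.
\end{prop}

\begin{proof}
Let $D\subset M$ be a ball of radius $1/\lambda$. A geodesic spends time $O(1/\lambda)$ in $D$ during each unit time interval. By invariance of the Liouville measure,
\[
\int_D\pi_*\Big(\int\chi_T(t)\,q'\circ\varphi_t\,dt\Big)\le\frac{CT}\lambda\|q'\|_{L^1}.
\]
By \eqref{cohom}, the contribution of $h$ to the function $W$ in \eqref{decomp} is $O(\delta T)$ pointwise. With Lemma \ref{split} we obtain
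\[
\lambda^2\int_D|\pi_*W|\le CT\big(\delta+\delta^{61/60}+\lambda\delta^{7/5}\big)\le C\delta T.
\]
Summing over a cover of $M$ by such balls and using \eqref{kernel} gives $\|\Pi_\lambda\psi_1\|_\infty\le C\lambda\delta T$. The term $\psi_2$ is bounded by \eqref{almost}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Recall that $\|\psi-\Pi_\lambda\psi\|_\infty\le C\lambda^{-2}$. Take $\lambda=(\delta T)^{-1/3}$ in Proposition \ref{low}. Together with \eqref{almost}, this gives
\[
\|u\|_\infty+|\tau|\le C(\delta T)^{2/3}\le C\big(\eps\log(1/\eps)\big)^{2/3}.
\]
The diffeomorphism of Lemma \ref{gauge} pulls the original metric $g$ back to $e^{2u}(g_0+\tau)$. Its inverse is the required map $F$.
\end{proof}

Under the hypothesis of Remark \ref{higher}, elliptic regularity for \eqref{curv} bounds $\Delta\psi$ in $C^k$. Then $\|\psi-\Pi_\lambda\psi\|_\infty\le C\lambda^{-k-2}$. The remark follows by taking $\lambda=(\delta T)^{-1/(k+3)}$ and $\sigma<1/(k+3)$.

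\section{Optimality of the rate}\label{sec:sharp}

In this section the background metric is $g_0$. We will add a small bump at a point to which geodesics rarely return.

\begin{lem}\label{rare}
Let $D\subset M$ be an open disc. There is $c_2>0$ such that for every small $r$ some $x\in D$ has the following property: no geodesic segment of length $c_2\log(1/r)$ passes through $B(x,r)$ more than twice.
\end{lem}

\begin{proof}
Lift $D$ to $\tilde M$. For nontrivial deck transformations $\gamma_1,\gamma_2$, let $\Theta(x)\in\R/2\pi\mathbb Z$ be the oriented angle at $x$ between the segments to $\gamma_1x$ and $\gamma_2x$. Three passages through $B(x,r)$ produce a pair with $|\Theta(x)-\pi|\le Cr$, whose displacements are at most $c_2\log(1/r)+C$. There are $O(r^{-2bc_2})$ pairs with such displacements.

By Lemma \ref{dist}, the first two derivatives of $\Theta$ are bounded uniformly in the pair. Let $J_i$ be the Jacobi solution along $[\gamma_ix,x]$ with initial data $(0,1)$, evaluated at $x$. Suppose $\Theta(x)$ is near $\pi$, and move $x$ at unit speed normally to one of the segments. With the far endpoints held fixed, the angle changes at rate $\dot J_1/J_1+\dot J_2/J_2$, up to $O(|\Theta-\pi|)$. The motion of $\gamma_ix$ contributes at most $1/J_i$. Hence
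\[
|\nabla\Theta|\ge\sum_i\frac{\dot J_i-1}{J_i}-C|\Theta-\pi|.
\]
Since $\dot J_i\ge\cosh(2ai_0)>1$ and $\dot J_i/J_i\ge a$, the sum is bounded below by a positive constant. So each pair excludes a subset of $D$ of area $O(r)$. If $2bc_2<1$, these sets do not cover $D$ when $r$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Choose $D$ so that $K_{g_0}\in(-b^2,-a^2)$ on its closure, and take $x$ from Lemma \ref{rare}. Let $\zeta\ge0$ be smooth, with $\zeta(s)=1-s$ for $s\le1/2$ and $\zeta(s)=0$ for $s\ge1$. Set
\[
g=e^{2u}g_0,\qquad u=\eta r^2\zeta\big(d(x,\cdot)^2/r^2\big).
\]
By \eqref{curv}, $K_g-K_{g_0}=O(\eta)$. We fix $\eta>0$ so small that $K_g\in[-b^2,-a^2]$. As $r\to0$, we have $K_g=K_{g_0}(x)+4\eta+o(1)$ on $B(x,r/2)$.

Apply Lemma \ref{rare} to high iterates of a closed $g_0$-geodesic of length $l$. It shows that this geodesic passes through $B(x,r)$ at most $Cl/\log(1/r)$ times. Each passage adds $O(r^3)$ to its length when measured in $g$. Since also $g\ge g_0$,
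\[
1\le\frac{\cL_g}{\cL_{g_0}}\le1+\frac{Cr^3}{\log(1/r)}.
\]
Given a small $\eps$, choose $r$ so that the right side equals $1+\eps$. Then $r^2$ is comparable to $(\eps\log(1/\eps))^{2/3}$.

Let $F:(M,g)\to(M,g_0)$ be a $(1+\theta)$-biLipschitz homeomorphism, where we may assume $\theta\le1$. Take $x'$ at distance $2r$ from $x$. A ball of radius $s=r/4$ on which the curvature is $K+o(1)$ has area $\pi s^2(1-(K+o(1))s^2/12)$. So the areas of the $g$-balls of radius $s$ about $x$ and $x'$ have ratio $1-(\eta/3+o(1))s^2$.

Up to factors $1+O(\theta)$, these areas equal those of the $g_0$-balls of radius $s$ about $F(x)$ and $F(x')$. The latter have ratio $1+o(s^2)$, because their centers are $O(r)$ apart. Therefore $\theta\ge cr^2$, as required.
\end{proof}

\begin{thebibliography}{GKL22}

\bibitem[But25a]{Butt1} K. Butt, \emph{Quantitative marked length spectrum rigidity}, Geom. Topol. \textbf{29} (2025), 3995--4054.

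\bibitem[But25b]{Butt2} K. Butt, \emph{Quantitative marked length spectrum rigidity for surfaces}, arXiv:2509.16829.

\bibitem[Cro90]{Croke} C. Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. \textbf{65} (1990).

\bibitem[CD04]{CD} C. Croke and N. Dairbekov, \emph{Lengths and volumes in Riemannian manifolds}, Duke Math. J. \textbf{125} (2004).

\bibitem[GoL21]{GoL} S. Gou\"ezel and T. Lefeuvre, \emph{Classical and microlocal analysis of the X-ray transform on Anosov manifolds}, Anal. PDE \textbf{14} (2021).

\bibitem[GBL]{GBL} Y. Guedes Bonthonneau and T. Lefeuvre, \emph{Radial source estimates in H\"older--Zygmund spaces for hyperbolic dynamics}, arXiv:2011.06403.

\bibitem[Gui17]{Gui} C. Guillarmou, \emph{Invariant distributions and X-ray transform for Anosov flows}, J. Differential Geom. \textbf{105} (2017).

\bibitem[GKL22]{GKL} C. Guillarmou, G. Knieper and T. Lefeuvre, \emph{Geodesic stretch, pressure metric and marked length spectrum rigidity}, Ergodic Theory Dynam. Systems \textbf{42} (2022).

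\bibitem[GL19]{GL} C. Guillarmou and T. Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. \textbf{190} (2019).

\bibitem[GLP]{GLP} C. Guillarmou, T. Lefeuvre and G. Paternain, \emph{Marked length spectrum rigidity for Anosov surfaces}, arXiv:2303.12007.

\bibitem[GK80]{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved $2$-manifolds}, Topology \textbf{19} (1980).

\bibitem[HP75]{HP} M. Hirsch and C. Pugh, \emph{Smoothness of horocycle foliations}, J. Differential Geom. \textbf{10} (1975).

\bibitem[Kat88]{Katok} A. Katok, \emph{Four applications of conformal equivalence to geometry and dynamics}, Ergodic Theory Dynam. Systems \textbf{8*} (1988).

\bibitem[Ota90]{Otal} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. \textbf{131} (1990).

\bibitem[SU04]{SU} P. Stefanov and G. Uhlmann, \emph{Stability estimates for the X-ray transform of tensor fields and boundary rigidity}, Duke Math. J. \textbf{123} (2004).

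\bibitem[Tro92]{Tromba} A. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.

\bibitem[Wid71]{Widman} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. \textbf{5} (1971).

\end{thebibliography}

\end{document}
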